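# Harer stability and the Madsen–Weiss theorem for topological 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homology of the classifying space of the homeomorphism group of a simply connected topological 4-manifold stabilises under connected sum with $S^2\times S^2$. The isomorphism range is the same as in high dimensions. We identify the stable homology with that of the infinite loop space of a Thom spectrum. We also determine the homotopy type of the topological cobordism category in dimension four, the one dimension in which it was unknown.

## 1. Introduction

Harer [Ha] proved that the homology of the moduli space of surfaces stabilises with the genus, and Madsen and Weiss [MW] computed the stable homology. Eliashberg, Galatius and Mishachev [EGM] reproved the second theorem in the form "after stabilisation, every formal fibration is cobordant to a genuine one". They point out that Harer stability is the only step of their proof that needs the fibres to be surfaces. The best results known for other even-dimensional fibres are the following.

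* Galatius and Randal-Williams proved both theorems for smooth simply connected manifolds of dimension $2n\ge 6$ [GRW1, GRW2, GRW3]. Their computation of the infinitely stabilised homology also holds for smooth 4-manifolds.
* Kupers [Ku] proved stability for homeomorphism groups when $2n\ge6$.
* Gomez Lopez and Kupers [GK] computed the homotopy type of the topological cobordism category in all dimensions $d\neq4$, extending [GMTW].
* Konno and Lin [KL] proved that stability *fails* for diffeomorphism groups of simply connected 4-manifolds, in every positive degree.

Stability for homeomorphism groups of 4-manifolds is recorded as open in the 2026 survey [Ko]. We prove it, together with the Madsen–Weiss theorem.

Write $H=S^2\times S^2$. A *hyperbolic pair* in a symmetric bilinear form $\mathsf Q$ is a pair $(a,b)$ with $a\cdot a=b\cdot b=0$ and $a\cdot b=1$. Let $w(\mathsf Q)$ be the maximal number of mutually orthogonal hyperbolic pairs, and put
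$$g(\mathsf Q)=\max_j\big(w(\mathsf Q\oplus \mathsf Q_H^{\oplus j})-j\big).$$
The *genus* $g(W)$ of an oriented 4-manifold is that of its intersection form $\mathsf Q_W$. Thus $g(W\#H)=g(W)+1$. If $W$ is closed and simply connected, then $g(W)\ge\min(b^+,b^-)-1$.

**Theorem A.** *Let $W$ be a compact simply connected topological 4-manifold with non-empty boundary. The stabilisation map*
$$H_k(B\mathrm{Homeo}_\partial(W);\mathbb Z)\to H_k(B\mathrm{Homeo}_\partial(W\#H);\mathbb Z)$$
*is surjective if $g(W)\ge 2k+2$ and bijective if $g(W)\ge 2k+3$.*

Throughout, $\theta$ means either "oriented" or "spin". Let $MT\theta$ be the Thom spectrum of the inverse of the universal $\mathbb R^4$-bundle over $B\mathrm{STop}(4)$, respectively over $B\mathrm{SpinTop}(4)$, the homotopy fibre of $w_2$. Call a compact $\theta$-manifold *admissible* if it is simply connected and, in the oriented case, not spin. Every compact simply connected 4-manifold is admissible for one choice of $\theta$. Let $\mathrm{Homeo}^\theta_\partial(W)$ be the group of automorphisms of the $\theta$-manifold $W$ that are the identity on the boundary.

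**Theorem B.** *Let $W$ be admissible, with or without boundary. The Pontryagin–Thom map*
$$\alpha_W\colon B\mathrm{Homeo}_\partial^\theta(W)\to\Omega^\infty_0MT\theta$$
*is an isomorphism on $H_k(-;\mathbb Z)$ if $g(W)\ge2k+3$.*

For closed non-spin $W$ the group is $\mathrm{Homeo}^+(W)$. For closed spin $W$ it is an extension of $\mathrm{Homeo}^+(W)$ by $\mathbb Z/2$. If $\partial W$ is non-empty and connected, it is $\mathrm{Homeo}_\partial(W)$.

**Theorem C.** *The category $\mathcal C$ of 4-dimensional topological $\theta$-cobordisms satisfies $B\mathcal C\simeq\Omega^{\infty-1}MT\theta$. The same holds for unoriented cobordisms, with $B\mathrm{Top}(4)$ as base space.*

Section 8 deduces an analogue of the Mumford conjecture and a stable smoothing theorem for bundles.

The main difficulty in Theorem A is the following. One must find an $S^2\times S^2$-summand disjoint from several given summands that intersect one another. In dimension four the complement of their union has an uncontrolled fundamental group, so Freedman's theorem does not apply there. We therefore introduce a larger complex, in which summands may intersect provided that their complement is simply connected. Casson's finger moves show that it is highly connected. The intersections are then removed by a combinatorial induction, with no further Whitney moves.

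The surrounding framework has known models. Section 4 is Quillen's argument as in [GRW2], and Section 5 follows the strategy of [GRW3]. Sections 6 and 8 follow [GMTW]. Section 7 is a discrete form of the surgery on morphisms of [GMTW, GRW1], designed to need no smooth structure.

## 2. Conventions and quoted results

Manifolds are topological and submanifolds are locally flat. We freely use:

* collars and isotopy extension [EK, KS];
* normal bundles, transversality and general position in dimension four [FQ, Ch. 8–9];
* product neighbourhoods of compact subsets of a fibre of a submersion [Si, §6], [KS, Essay II].

We also use the following three theorems. Further quoted results are stated where they are needed.

**(F)** [Fr], [FQ, §5.1], [PRT]. *In a simply connected 4-manifold, every hyperbolic pair is represented by two embedded spheres with trivial normal bundles that meet transversely in one point.*

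**(Q)** [GRW2, Theorem 3.2, applied to the even sublattice]. *Let $K^a(\mathsf Q)$ be the complex whose simplices are finite sets of mutually orthogonal hyperbolic pairs. It is $n$-connected if $g(\mathsf Q)\ge2n+4$.*

**(MT)** (Mather–Thurston [Th, McD]). *If $V$ is the interior of a compact connected manifold with non-empty boundary, then $B\mathrm{Homeo}_c(V)^\delta\to B\mathrm{Homeo}_c(V)$ is acyclic.*

For connected $W$ with $\partial W\ne\emptyset$, let $G(W)$ be the *discrete* group of $\theta$-homeomorphisms that are the identity near $\partial W$. It is a union of isotopy classes in $\mathrm{Homeo}_c(\operatorname{int}W)$. By (MT) it has the homology of $B\mathrm{Homeo}^\theta_\partial(W)$.

Open embeddings induce maps on the homology of these compactly supported groups. Isotopic embeddings induce the same map, because on each compact set they differ by a compactly supported homeomorphism.

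For an ordered set $L$ of *labels*, let $\Delta^L$ be the full simplex on $L$.

**Lemma 2.1.** *Let $X=\operatorname{hocolim}_TX_T$, where $T\mapsto X_T$ is a contravariant functor on the non-empty finite subsets of $L$. If all the maps $X_T\to X_{T'}$ are isomorphisms on $H_q$ for $q\le k$, then so is each $X_T\to X$.*

*Proof.* The rows $q\le k$ of the spectral sequence of the homotopy colimit compute the homology of the contractible space $\Delta^L$ with local coefficients. ∎

## 3. The complex of $S^2\times S^2$-summands

Let $H^\circ=H\setminus\operatorname{int}D^4$. Let $C\subset H^\circ$ be the union of $S^2\vee S^2$ and an arc, the *tether*, joining a point of the first sphere other than the wedge point to $\partial H^\circ$. Fix a boundary chart at the end of the tether.

Let $V$ be a simply connected oriented 4-manifold, possibly non-compact, with $H_2(V)$ finitely generated. Suppose given an infinite set of points of $\partial V$, the *feet*, each with a germ of an oriented boundary chart.

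A *core* is the germ along $C$ of an orientation-preserving open embedding of a neighbourhood of $C$ into $V$ that matches the chart at the end of the tether with the chart at some foot. We use the same letter for a core and for its image of $C$.

A core determines a hyperbolic pair. By (F), every hyperbolic pair comes from a core at any prescribed foot. The complement of a core is simply connected by van Kampen's theorem.

Let $K(V)$ be the simplicial complex of finite sets of disjoint cores.

**Theorem 3.1.** *$K(V)$ is $n$-connected if $g(V)\ge 2n+4$.*

Define $F(V)\supset K(V)$ to have the same vertices. A finite set $S$ of cores is a simplex of $F(V)$ if:

1. its cores meet only in finitely many transverse double points, away from tethers and wedge points;
2. their hyperbolic pairs are mutually orthogonal;
3. the complement $V\setminus S$ of their union is simply connected.

**Lemma 3.2.** *Let $S_1,\dots,S_m$ be simplices of $F(V)$, and let $h$ be a hyperbolic pair orthogonal to all their vertices. Then $h$ is represented by a core $v$ such that every $S_j\cup\{v\}$ is a simplex of $F(V)$.*

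*Proof.* Let $Y$ be the union of all the cores occurring in the $S_j$, which we call old. Choose a core $v$ representing $h$ at an unused foot.

*General position.* Cores from different $S_j$ may meet wildly, so some care is needed. Call a point of $Y$ *regular* if near it $Y$ is a single flat 2-dimensional sheet, and each old core either contains this sheet or misses it.

Regular points are dense in each old sphere $\Sigma$. To see this, discard from $\Sigma$ the finitely many wedge points and tether ends. For each old core $u$, discard also the frontier of $\Sigma\cap u$ in $\Sigma$. The discarded set is nowhere dense, and the remaining points are regular by invariance of domain.

By small isotopies, make the tether and wedge point of $v$ miss $Y$, and make $v$ miss the old tethers and wedge points. These are open conditions, so they can be achieved for one old core at a time.

Now treat the old spheres in turn. Suppose that $v$ meets the spheres already treated transversely at regular points. Near these points it is automatically transverse to the next sphere $\Sigma$. Make it transverse to $\Sigma$ elsewhere by a small isotopy, and slide the new intersection points along $\Sigma$ to nearby regular points. In the end $v$ meets $Y$ transversely in finitely many regular points. So each $S_j\cup\{v\}$ satisfies (1) and (2).

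*Killing the fundamental groups.* Fix $S=S_j$ and put $\pi=\pi_1(V\setminus(S\cup v))$. Since $V\setminus S$ is simply connected, $\pi$ is normally generated by the meridians of the two spheres of $v$. Since $V\setminus v$ is simply connected, $\pi$ is also normally generated by the meridians of $S$.

By (2), each sphere of $S\cup v$ has a dual homology class that is orthogonal to all the other spheres. So every meridian is null-homologous in the complement, and $\pi$ is perfect.

It follows that $\pi=[\pi,\pi]$ is normally generated by the commutators $[x,y]$, where $x$ is conjugate to a meridian of $v$ and $y$ to a meridian of $S$. Finitely many of these commutators suffice, since $\pi$ is normally generated by two elements.

Each such commutator is specified, up to conjugacy, by an arc from $v$ to $S$. A finger move of $v$ along the arc changes the fundamental group of the complement by killing that commutator [Ca], [FQ, §1.5]. Choose the arcs disjoint, starting off $Y$, ending at regular points off $v$, and with interiors missing $Y\cup v$. After these finger moves $\pi$ is trivial.

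The moves are ambient isotopies of $v$, so $v$ is still a core representing $h$. It still meets $Y$ transversely at regular points. For another simplex $S_i$, each move is either a finger move through $S_i$ or an isotopy supported away from $S_i$. So $\pi_1(V\setminus(S_i\cup v))$ is replaced by a quotient. We may therefore treat $j=1,\dots,m$ in turn. ∎

**Lemma 3.3.** *$F(V)$ is $n$-connected if $g(V)\ge2n+4$.*

*Proof.* Let $A\subset F(V)$ be a finite subcomplex. For a simplex $S$, let $S^\perp\subset \mathsf Q_V$ be the orthogonal complement of its hyperbolic pairs. Inside the abstract join $A*K^a(\mathsf Q_V)$ form
$$J=K^a(\mathsf Q_V)\cup\bigcup_{S\in A}S*K^a(S^\perp).$$
If $\dim S=p$, then $g(S^\perp)=g(V)-p-1$, so $K^a(S^\perp)$ is $(n-p-1)$-connected by (Q). Thus $J$ is obtained from the $n$-connected complex $K^a(\mathsf Q_V)$ by attaching the contractible complexes $S*K^a(S^\perp)$ along the $(n-1)$-connected complexes $\partial S*K^a(S^\perp)$. Hence $J$ is $n$-connected.

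A sphere of dimension at most $n$ in $A$ therefore contracts in a finite subcomplex $J_0\supset A$ of $J$. The subcomplex $A$ is full in $J_0$. Extend the inclusion $A\to F(V)$ over $J_0$ one vertex at a time, sending each hyperbolic pair $h$ to a core that represents it. This is possible by Lemma 3.2, applied to the images of those simplices of the link of $h$ on which the map is already defined. So the sphere contracts in $F(V)$. ∎

*Proof of Theorem 3.1.* We use induction on $n$, for all $V$ at once. The case $n=-1$ follows from (Q) and (F).

Call a simplex $S$ of $F(V)$ *bad* if each of its cores meets another of its cores. The simplices with no bad face are exactly those of $K(V)$, and the union of two bad faces of a simplex is bad. For bad $S$, let $G_S$ consist of those simplices $T$ of the link of $S$ for which all bad faces of $S\cup T$ lie in $S$. The bad simplex lemma [HV, Corollary 2.2] says that $K(V)$ is $n$-connected provided that $F(V)$ is $n$-connected and each $G_S$ is $(n-\dim S)$-connected.

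A simplex of $G_S$ is a set of disjoint cores missing $S$. Conversely, any such set $T$ lies in $G_S$: since $V\setminus S$ is simply connected, so is $V\setminus(S\cup T)$. Hence
$$G_S=K(V\setminus S).$$

The manifold $V\setminus S$ satisfies our standing hypotheses. The exact sequence of the pair $(V,V\setminus S)$ and duality show that $H_2(V\setminus S)$ is finitely generated and maps onto $S^\perp$. This map preserves intersection numbers. A bad simplex has dimension $p\ge1$, so
$$g(V\setminus S)\ge 2n+4-(p+1)\ge2(n-p)+4 .$$
By induction, $G_S$ is $(n-p)$-connected. Lemma 3.3 completes the proof. ∎

## 4. Homological stability

The stabilisation map $s$ is induced by $W\subset W\natural H^\circ=W\#H$. Here the two boundaries are identified by a homeomorphism supported near the ball along which the sum is formed. By isotopy invariance, the map on homology depends only on the boundary component containing that ball.

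Theorem A is the oriented case of the following statement.

**Theorem 4.1.** *Let $W$ be a compact simply connected $\theta$-manifold with $\partial W\neq\emptyset$, and let $g=g(W)$. Then $s\colon H_k(G(W))\to H_k(G(W\#H))$ is surjective if $g\ge2k+2$ and bijective if $g\ge2k+3$.*

*Proof.* Put $W'=W\#H$. Choose an infinite ordered set $L$ of feet in the relevant boundary component. The group $G(W')$ acts on $K(W')$ and preserves feet.

For a $p$-simplex $\sigma$, cut off thin regular neighbourhoods of its cores. This leaves a manifold $W'_\sigma$ of genus $g-p$, with $W'=W'_\sigma\#(p+1)H$. The stabiliser of $\sigma$ is the compactly supported group of $\operatorname{int}W'\setminus\sigma$, and this manifold is isotopy equivalent to $\operatorname{int}W'_\sigma$. So the stabiliser has the homology of $G(W'_\sigma)$, and forgetting a vertex induces $s$.

*Orbits.* If $g\ge3$, then $K(W')$ is connected. Adjacent vertices $u,v$ satisfy $W'_u\cong W'_{\{u,v\}}\#H\cong W'_v$ relative to the boundary, so all the $W'_v$ are isomorphic. This proves cancellation: if $U\#H\cong U'\#H$ relative to the boundary and $g(U)\ge3$, then $U\cong U'$ relative to the boundary.

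Consequently $W'_\sigma$ is independent of the $p$-simplex $\sigma$ when $g-p\ge3$. Gluing back the neighbourhoods of the cores, we see that $G(W')$ is then transitive on the $p$-simplices with given feet. Such simplices exist when $g-p\ge2$, by (Q) and (F).

*Induction on $k$.* The case $k=0$ is trivial. Consider the augmented spectral sequence
$$E^1_{p,q}=\bigoplus_{\text{orbits of }p\text{-simplices }\sigma}H_q(G(W'_\sigma)),\qquad p\ge-1 .$$
By Theorem 3.1 it converges to zero for $2(p+q)\le g-3$.

Recording the feet gives a chain map from the row $E^1_{*,q}$ to the acyclic complex $\tilde C_*(\Delta^L)\otimes H_q(G(W'))$. For $q<k$, induction shows that this map is surjective when $g-p\ge2q+2$ and bijective when $g-p\ge2q+3$. Hence
$$E^2_{p,q}=0\quad\text{if } q<k\text{ and }g-p\ge2q+3.\tag{4.1}$$

Suppose $g\ge2k+2$. Then (4.1) applies whenever $p+q=k$ and $p\ge1$. So $E^2_{-1,k}=0$, which means that $d^1\colon E^1_{0,k}\to H_k(G(W'))$ is onto. Now $E^1_{0,k}=\bigoplus_LH_k(G(W))$ and $d^1=s\circ\Sigma$, where $\Sigma$ adds the components. Thus $s$ is onto.

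Suppose $g\ge2k+3$. Then (4.1) also applies whenever $p+q=k+1$ and $p\ge2$, so $E^2_{0,k}=0$. Both faces of an edge induce the stabilisation map, so $\Sigma\circ d^1=0$ on $E^1_{1,k}$. If $s(x)=0$, place $x$ in one summand of $E^1_{0,k}$. It is a cycle, hence a boundary, and so $x=\Sigma(x)=0$. ∎

## 5. Gluing on other cobordisms

Call a cobordism $M\colon P\to Q$ *$\kappa$-connected* if the pair $(M,P)$ is $\kappa$-connected. Gluing on a 1-connected $\theta$-cobordism preserves admissibility and does not decrease the genus.

For a non-empty closed $\theta$-manifold $P^3$, let $\mathcal G(P)$ be the discrete groupoid of admissible manifolds with collared boundary $P$. Its automorphism groups are the groups $G(W)$. Let $\mathcal G_\infty(P)$ be its colimit under stabilisation at a chosen ball in $P$. We picture its objects as manifolds $W\natural H^\circ\natural H^\circ\natural\cdots$. The set $\pi_0\mathcal G_\infty(P)$ of *stable classes* does not depend on the ball.

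**Theorem 5.1.** *Let $M\colon P\to Q$ be a 1-connected $\theta$-cobordism with $Q\ne\emptyset$. Gluing on $M$ is a bijection on stable classes. For admissible $W$ with boundary $P$, the map $H_k(G(W))\to H_k(G(W\cup M))$ is bijective if $g(W)\ge2k+3$.*

*Proof.* Call $M$ an *equivalence* if the conclusion holds for it. Choose a thickened arc in $M$ from $P$ to $Q$, and stabilise at its two ends. Then gluing on $M$ commutes with stabilisation. By Theorem 4.1, $M$ is an equivalence exactly when it induces an isomorphism $H_*\mathcal G_\infty(P)\to H_*\mathcal G_\infty(Q)$.

The arcs can be chosen compatibly along a composite. So equivalences have the two-out-of-three and two-out-of-six properties. Product cobordisms are equivalences.

**Step 1: 2-handles.** Let $M$ be the trace of a surgery on $S^1\times D^2\subset S^1\times\mathbb R^2\subset P$, and choose the stabilising ball away from $S^1\times\mathbb R^2$. The reversed cobordism $\bar M\colon Q\to P$ is again a 2-handle. By two-out-of-six, it suffices to show that $D=M\cup\bar M\colon P\to P$ is an equivalence for every such $M$.

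For $t\in L=(2,3)$, let $k_t=S^1\times\{(t,0)\}$, a framed knot. A *disc with label $t$* in $W\in\mathcal G_\infty(P)$ is the germ along $D^2\times0$ of an embedding $D^2\times\mathbb R^2\to W$ that is given near the boundary by $k_t$, its framing and the collar. Let $X(W)$ be the complex of finite sets of disjoint discs whose complement is simply connected and, in the oriented case, not spin.

*Claim: $X(W)$ is contractible.*

We use the following observation.

$(*)$ Let $\sigma$ be a simplex, possibly empty, and let $d$ be a disc disjoint from $\sigma$. Suppose that a sphere $b$ of square zero misses $\sigma$ and meets $d$ transversely once. Then $\sigma\cup\{d\}$ is a simplex.

Indeed, $b$ kills the meridian of $d$. Also, a class of odd square in the complement of $\sigma$ can be made orthogonal to $d$ by adding a multiple of $b$.

Let $A$ be a finite subcomplex, with vertices $d_1,\dots,d_m$. Choose $m+1$ of the summands $H^\circ$ of $W$ that miss these discs. Let $a_i,b_i$ be their spheres, for $0\le i\le m$.

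For $i=1,\dots,m$ in turn, replace $d_i$ by a disc $d_i'$ constructed as follows.

* Take a parallel copy of $d_i$ with a new label, so close to $d_i$ that it misses the current neighbours of $d_i$.
* Tube it to $a_i$ along an arc that otherwise avoids $d_i$, those neighbours, and all the $a_j$ and $b_j$.
* Perturb it to be in general position with $d_1',\dots,d'_{i-1}$.

By $(*)$ with $b=b_i$, every current simplex containing $d_i$ spans a simplex with $d_i'$. So each replacement is a homotopy of the map $A\to X(W)$. In the end $b_i$ meets $d_i'$ once and misses the other $d'_j$.

Now choose a new label $t$ and a generically immersed disc $d$ bounded by $k_t$ that misses the chosen summands. In the spin case its relative normal Euler number is even, because the spin structure extends over $M$. In the oriented case we make it even by tubing to a sphere of odd square if necessary. Adding cusps then makes it zero.

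Remove the intersections of $d$ with each $d_i'$ by tubing along $d'_i$ into parallel copies of $b_i$. Tube $d$ to $a_0$, and remove its double points by tubing into parallel copies of $b_0$. These operations preserve the framing. The result is a disc disjoint from all the $d_i'$, with dual sphere $b_0$. By $(*)$ it is a cone point for the image of $A$. This proves the claim.

By the claim, $\mathcal G_\infty(P)$ is the homotopy colimit, over finite non-empty $T\subset L$, of the groupoids of pairs $(W,\sigma)$ with label set $T$. Let $P_T$ be the result of surgery on the knots $k_t$, $t\in T$. Reattaching the 2-handles defines a functor from $\mathcal G_\infty(P_T)$ to this groupoid of pairs. It is bijective on isomorphism classes. As in Section 4, it is a homology isomorphism on automorphism groups.

The cobordism $D$ is a product outside $S^1\times D^2$, so gluing it on is compatible with this resolution. On $\mathcal G_\infty(P_T)$ it acts by the doubled trace of surgery on $S^1\times 0\subset P_T$. Since $T\neq\emptyset$, this knot is a zero-framed unknot in $P_T$. The doubled trace is therefore $(P_T\times I)\#H$, which is an equivalence by Theorem 4.1. So $D$ is an equivalence.

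**Step 2: 3-handles and 4-handles.** Suppose $M$ is a 3-handle attached along a non-separating sphere in $P$. Choose a knot meeting the sphere once, framed so that the $\theta$-structure extends over the trace of surgery on it. The reverse of this trace is a 2-handle that cancels $M$. So $M$ is an equivalence.

For an arbitrary 3-handle $M\colon P\to Q$, the manifold $P$ is obtained from $Q$ by surgery on a framed 0-sphere. Take parallel copies of this 0-sphere, labelled by $L$. Resolve $\mathcal G_\infty(Q)$ by sets of disjoint arcs bounding these copies. Here an arc is a germ of a $\theta$-embedding of the thickened cocore $D^1\times\mathbb R^3$, standard at its ends.

Arcs exist with every label; in the spin case one may have to twist the framing. Their complements are admissible. Any finite set of arcs is disjoint from a further arc, so the complex is contractible.

The term with label set $T$ has the homology of $\mathcal G_\infty(Q_T)$, where $Q_T$ is the result of the corresponding surgeries. For $|T|\ge2$ the face maps attach non-separating 3-handles. For $|T|=1$ the augmentation attaches $M$. By Lemma 2.1, $M$ is an equivalence.

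A 4-handle $Q\sqcup S^3\to Q$ with $Q\neq\emptyset$ cancels a 3-handle $Q\to Q\sqcup S^3$, so it is an equivalence too.

**Step 3: the general case.** Note that $M$ need not have a handle decomposition.

Every closed connected 3-dimensional $\theta$-manifold is obtained from $S^3$ by a $\theta$-cobordism made of 2-handles. This is the Lickorish–Wallace theorem in the oriented case and [Ka] in the spin case. Hence there are cobordisms $S^3\to P$ and $Q\to S^3$ made of the handles already treated. Composing with them, we may assume that $M$ is a closed simply connected manifold $N$ with two discs removed.

The manifold $N\#\bar N$ has signature zero and Kirby–Siebenmann invariant zero. By Freedman's classification [Fr, FQ], it is $S^4$ or a connected sum of $S^2$-bundles over $S^2$. So both $M\cup\bar M$ and $\bar M\cup M$ are made of 2-handles. By two-out-of-six, $M$ is an equivalence. ∎

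## 6. The cobordism category

For a presheaf $\mathcal X$ of spaces or groupoids on the category of smooth manifolds, put $|\mathcal X|=\operatorname{hocolim}_{[n]}\mathcal X(\mathbb A^n)$, where $\mathbb A^n$ is the extended $n$-simplex. We use the following standard facts [BBP, §1], [ADH, Appendix A].

**(S1)** The functor $|-|$ preserves homotopy colimits. It inverts every map that is a weak equivalence on germs at $0\in\mathbb R^n$ for all $n$.

**(S2)** If $\mathcal X$ is a stack, then $[U,|\mathcal X|]$ is the set of concordance classes in $\mathcal X(U)$. The stack of bundles with topological structure group $G$ realises to $BG$.

Only the parameter manifolds $U$ are smooth. All families over them are topological.

Let $\mathcal C_p$ be the stack of bundles of chains $P_0\to\dots\to P_p$ of compact 4-dimensional $\theta$-cobordisms. The semi-simplicial space $[p]\mapsto|\mathcal C_p|$ is the nerve of the cobordism category, and $B\mathcal C$ is its realisation. Let $\mathcal C^\kappa\subset\mathcal C$ consist of the chains of $\kappa$-connected cobordisms. Thus $\mathcal C^{-1}=\mathcal C$.

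### Long manifolds and cuts

A *long manifold* over $U$ consists of:

* a submersion $\pi\colon W\to U$ with 4-dimensional fibres;
* a $\theta$-structure on its vertical tangent microbundle;
* a locally constant function $\varepsilon\colon W\setminus R\to\{\pm1\}$, where $R$ is closed and proper over $U$.

Two functions $\varepsilon$ are identified if they agree outside a larger such set. Long manifolds form a stack $\mathcal D$. If $W'\subset W$ is open and contains $R$, then
$$\big(W\times(-\infty,1)\big)\cup\big(W'\times\mathbb R\big)\longrightarrow U\times\mathbb R\tag{6.1}$$
is a concordance from $W$ to $W'$. There is a function $f\colon W\to\mathbb R$ such that $(\pi,f)$ is proper and $f$ has sign $\varepsilon$ outside a set proper over $U$. Such functions form a convex set.

A *cut* $c$ of $W$ consists of:

* a closed subset $A\subset W$ that equals $\{\varepsilon=-1\}$ outside a set proper over $U$, and whose frontier is a bundle $P$ of closed 3-manifolds;
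* a fibrewise locally flat *collar* $P\times[-1,1]\subset W$ that meets $A$ in $P\times[-1,0]$;
* a continuous function $\ell\colon U\to(0,1)$.

Write $A_t$ for the part of $W$ at or below the level $P\times\{t\}$. Put $c<c'$ if $A_1\subset\operatorname{int}A'_{-1}$ and $\ell<\ell'$. Let $\mathrm{Cut}(W)$ be the order complex of the cuts. A simplex $c_0<\dots<c_p$ determines cobordisms $M_i\colon P_{i-1}\to P_i$ between the middle levels of the collars. Let $\mathrm{Cut}^\kappa(W)$ be the subcomplex on which these cobordisms are $\kappa$-connected.

Suppose $\mathcal Z$ assigns an ordered simplicial complex naturally to each long manifold. We write $\mathcal D[\mathcal Z]$ for the realisation of the semi-simplicial stack of long manifolds equipped with a simplex of $\mathcal Z$. By (S1), a map $\mathcal Z\to\mathcal Z'$ that is an equivalence for germs of families induces an equivalence $\mathcal D[\mathcal Z]\to\mathcal D[\mathcal Z']$.

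**Lemma 6.1.** *The maps $\mathcal D[\mathrm{Cut}^\kappa]\to B\mathcal C^\kappa$ and $\mathcal D[\mathrm{Cut}]\to|\mathcal D|$ are equivalences.*

*Proof.* The first map is an equivalence in each simplicial degree. To see this, extend the two outermost collars outwards by open collars, which is a contractible choice. The natural concordance (6.1) then discards everything beyond them. What remains is a chain of cobordisms together with collars and increasing functions $\ell_i$. The collars and functions are again contractible choices.

For the second map, consider finitely many germs of cuts. Choose $a$ so large that in the central fibre all their sets $A_1$ lie in $\{f<a\}$. By transversality, the central fibre has a cut whose collar lies in $\{a<f<a+1\}$. Use a product neighbourhood of the compact set $f^{-1}[a,a+1]$ to extend it to nearby fibres, and give it a larger $\ell$. This germ is an upper bound for the given ones. So the germs of cuts form a directed set, and their order complex is contractible. ∎

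### Proof of Theorem C

For a long manifold, the proper map $(\pi,f)\colon W\to U\times\mathbb R$ has stable normal bundle $\mathbb R-T_\pi W$. Stable normal bundles of topological manifolds exist and are unique, also relatively [KS, Essay IV]. So the Pontryagin–Thom construction, performed simplex by simplex, gives a map
$$\alpha\colon|\mathcal D|\to\Omega^{\infty-1}MT\theta .$$
By Lemma 6.1 it suffices to show that $\alpha$ is an equivalence.

Let $X$ be a closed smooth manifold of dimension $k\ge3$. By topological transversality, $[X,\Omega^{\infty-1}MT\theta]$ is the bordism group of closed manifolds $M^{k+3}$ equipped with a map $u\colon M\to X$, a $\theta$-microbundle $\xi$ of rank 4, and a stable isomorphism $TM\oplus\mathbb R\cong u^*TX\oplus\xi$. The map $\alpha$ sends a long manifold to a transverse level set of $f$. We need two facts.

**(D)** The space $\mathrm{Top}/\mathrm{Top}(n)$ is $(n-1)$-connected for $n\ge5$ [KS, Essay V, §5]. So a stable isomorphism of rank $n$ microbundles over a complex of dimension less than $n$ comes from an actual isomorphism. This also holds relative to a subcomplex.

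**(G)** Let $N$ be a compact manifold of dimension at least 6, and let $X'$ be a manifold without boundary. A *formal submersion* near $N\times[-1,1]\subset N\times\mathbb R$ consists of a map $u$ to $X'$, a microbundle $\xi$ and an isomorphism $T(N\times\mathbb R)\cong u^*TX'\oplus\xi$. Suppose that it comes from a submersion near $\partial N\times[-1,1]$. Then it is homotopic, relative to a neighbourhood of that set, to one that comes from a submersion.

Statement (G) is Gauld's topological version of Phillips' theorem [Ga]. That theorem applies because $N\times[-1,1]$ is built from a collar of $\partial N\times[-1,1]$ by handles of index less than its dimension.

*Surjectivity on $[X,-]$.* Given $(M,u,\xi)$, facts (D) and (G) give a submersion $M\times(-1,1)\to X$ realising these data. Let $\varepsilon$ be the sign of the second coordinate. This is a long manifold with the required image.

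*Injectivity on $[X,-]$.* Suppose that $W_0$ and $W_1$ have the same image. Let $M_i\subset W_i$ be transverse level sets, with bicollars $M_i\times\mathbb R$. By (6.1), $W_i$ is concordant to $M_i\times(-1,1)$.

Let $N$ be a bordism from $M_0$ to $M_1$ carrying the bundle data. Map it to $X\times[0,1]$, using the collar coordinate near $\partial N$ and sending the interior into $X\times(0,1)$. On the collars of $\partial N\times\mathbb R$ we have the submersions $\pi_i\times\mathrm{id}$. By (D) they extend to a formal submersion.

Apply (G) to a slightly smaller copy of $N$, with target $X\times(0,1)$, and then attach infinite collars to $N$. We obtain a long manifold
$$\big(M_0\times(-\infty,0]\cup N\cup M_1\times[1,\infty)\big)\times(-1,1)\longrightarrow X\times\mathbb R,$$
where $\varepsilon$ is the sign of the last coordinate. This is the required concordance.

Every sphere is a retract of some such $X$, and so is a point. Hence $\alpha$ is bijective on $\pi_0$ and on free homotopy classes of spheres. Disjoint union makes $|\mathcal D|$ an H-space. It is grouplike, because $\pi_0\alpha$ is an additive bijection. So the components of both spaces are simple, and $\alpha$ is a weak equivalence.

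Nothing in this section used the nature of $\theta$, so the unoriented case follows too. ∎

## 7. Surgery on morphisms

**Theorem 7.1.** *For $\kappa=0,1$, the map $B\mathcal C^\kappa\to B\mathcal C^{\kappa-1}$ is an equivalence.*

The idea is to absorb points (for $\kappa=0$) or arcs (for $\kappa=1$) into the lower side of every cut. The old and new cuts will be joined by a zigzag of $\kappa$-connected cobordisms. We describe the constructions in one fibre. In a family, all conditions are imposed in every fibre.

### Surgery data

Let $\sigma=(c_0<\dots<c_p)$ be a simplex of $\mathrm{Cut}^{\kappa-1}(W)$. A *datum* is an open embedding $e\colon\mathbb R^\kappa\times\mathbb R^{4-\kappa}\to W$, with coordinates $(x,y)$. Its *axis* is $\{y=0\}$ and its *box* is $\{|x|\le3,\ |y|\le4\}$. It is *adapted* to $\sigma$ if the following holds for each cut in $\sigma$.

* For $\kappa=0$: the image of $e$ misses the collar.
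* For $\kappa=1$: the set $\{|x|\ge1\}$ lies below the collar. The preimage of the collar is either empty or consists of two slabs $I_\pm\times\mathbb R^3$. On each slab, $e$ is the product of a homeomorphism $I_\pm\to[-1,1]$ and an embedding $\mathbb R^3\to P$.

In either case, for each level $t$ of each collar,
$$e^{-1}(W\setminus A_t)=J\times\mathbb R^{4-\kappa}.\tag{7.1}$$
Here $J$ is empty, or the point $\mathbb R^0$, or an open interval with closure in $(-1,1)$.

A *state* is a finitely supported function $s$ from the set of data to $\{0,\frac12,1\}$, whose support consists of data adapted to $\sigma$ with disjoint boxes. Order the states pointwise using $\frac12\prec0$ and $\frac12\prec1$, with $0$ and $1$ incomparable. Call the resulting poset $\mathcal P(\sigma)$.

Let $Z_i(s)$ be the intersection of $M_i$ with the axes of those data for which $s(e)=1$. Call $s$ *effective* if every pair $(M_i,P_{i-1}\cup Z_i(s))$ is $\kappa$-connected. The effective states form a subposet $\mathcal P^+(\sigma)$. A state for $\sigma$ is also a state for each face of $\sigma$, and it remains effective if it was effective.

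**Lemma 7.2.** *For a germ of a family, $\mathcal P(\sigma)$ and $\mathcal P^+(\sigma)$ are contractible.*

*Proof.* Near a compact subset of the central fibre, the family and its collars are trivial. So adapted data in the central fibre with relatively compact image extend to germs. Disjointness and effectiveness can be tested in the central fibre, and we work there.

Let $s^\flat$ be obtained from $s$ by replacing each value $1$ by $\frac12$. The zigzag of order-preserving maps $s\succeq s^\flat\preceq0$ contracts $\mathcal P(\sigma)$.

Effective states exist. For $\kappa=0$, choose a point outside the collars in each component of each $M_i$. For $\kappa=1$, the pair $(M_i,P_{i-1})$ is 0-connected, and it becomes 1-connected after adding to $P_{i-1}$ finitely many arcs with ends on $P_{i-1}$. Since all the $M_j$ are 0-connected, these ends can be continued downwards past the collar of $c_0$, crossing each collar along a collar line. Make the arcs disjoint and thicken them.

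Now take a non-empty finite subposet of $\mathcal P^+(\sigma)$, involving data $e_1,\dots,e_m$. For each $i$, take a parallel axis $e_i(\mathbb R^\kappa\times\{y_i\})$ with $|y_i|$ slightly larger than 4. It misses the box of $e_i$, and also the box of each $e_j$ whose box is disjoint from that of $e_i$.

For generic $y_i$, these new axes are disjoint from one another inside the collars. A small perturbation outside the collars makes them disjoint everywhere. Thicken them to thin adapted data $e_i'$ with disjoint boxes.

Let $s'$ be the state with $s'(e_i')=s(e_i)$ and no other support. It is effective whenever $s$ is. Let $s''$ be obtained from $s'$ by replacing each value $0$ on $e_1',\dots,e_m'$ by $\frac12$. Let $\mathbf 1$ be the state equal to $1$ on all the $e'_i$. Then
$$s\ \succeq\ s+(s')^\flat\ \preceq\ s+s'\ \succeq\ s^\flat+s'\ \preceq\ s'\ \succeq\ s''\ \preceq\ \mathbf 1$$
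is a zigzag of order-preserving maps into $\mathcal P^+(\sigma)$. It ends in a constant map. ∎

Define
$$Y=\bigcup_\sigma\Delta^\sigma\times|\mathcal P(\sigma)|,\qquad Y^+=\bigcup_\sigma\Delta^\sigma\times|\mathcal P^+(\sigma)|,$$
where $\sigma$ runs over the simplices of $\mathrm{Cut}^{\kappa-1}(W)$. We triangulate both by the strict chains of pairs $(c,s)$ in the product order. By Lemma 7.2 and (S1), the maps
$$\mathcal D[Y^+]\to\mathcal D[Y]\to\mathcal D[\mathrm{Cut}^{\kappa-1}]\tag{7.2}$$
are equivalences.

### The surgery

To a vertex $(c,s)$ assign the numbers
$$t=-1+\frac1{1+\#s^{-1}(\frac12)}\in(-1,0],\qquad\tau=\frac{1+t+\ell}2\in(0,1).$$
Along a strict chain, $\tau$ increases strictly, and each set $A_t$ lies in the interior of the next.

We modify the *upper set* $W\setminus A_t$ inside the box of each datum in the support of $s$. With $J$ as in (7.1), the new upper set in the chart $e$ is
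$$\begin{aligned}
s(e)=0:&\quad \{x\in J\},\\
s(e)=1:&\quad \{x\in J,\ |y|>\tau\},\\
s(e)=\tfrac12:&\quad \{x\in J,\ |y|>\tau\}\cup\{|x|<3-\tau,\ \tau<|y|<4-\tau\}.
\end{aligned}$$
We call the last set in braces the *shell*. The frontier of the new upper set is a closed locally flat 3-manifold. In a family it is fibrewise locally flat, since the formulas are piecewise linear in $(x,|y|)$ and the endpoints of $J$ vary continuously.

Along a chain, the closure of each new upper set lies in the preceding one, except at a datum whose value passes from $\frac12$ to $0$. At each such datum we change the ambient manifold, as follows.

Let $N=\{|x|\le2,\ |y|\le2\}$, a 4-ball. Its boundary is the union of $\partial_xN=\{|x|=2\}$ and $\partial_yN=\{|y|=2\}$; the first of these is empty for $\kappa=0$. Let $O=W\setminus\operatorname{int}N$. Let $N'$ be a copy of $N$, and let $N''$ be a copy with reversed orientation. Form a manifold $W^\sharp$ by gluing

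* $O$ to $N$, and $N'$ to $N''$, along $\partial_yN$;
* $O$ to $N'$, and $N$ to $N''$, along $\partial_xN$.

It contains $W\setminus\partial_xN$ as an open subset of $O\cup N$. It also contains $W\setminus\partial_yN$ as an open subset of $O\cup N'$. Their $\theta$-structures agree on the overlap and extend uniquely over the ball $N''$.

For the value $0$, the set $\partial_xN$ lies strictly below the frontier. We place the frontier in $W^\sharp$ by the first embedding, and declare the rest of $W^\sharp$ to be lower.

For the value $\frac12$, the set $\partial_yN$ lies in the shell. We place the frontier in $W^\sharp$ by the second embedding, and declare the rest of $W^\sharp$ to be upper.

In $W^\sharp$ the upper sets are strictly nested. If only one of the values $0,\frac12$ occurs in a chain, then the regions between the frontiers in $W$ and in $W^\sharp$ are canonically identified. So taking the regions between consecutive frontiers is compatible with faces. This defines a map
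$$\Phi\colon\mathcal D[Y]\to B\mathcal C .$$

**Lemma 7.3.** *$\Phi$ maps $\mathcal D[Y]$ into $B\mathcal C^{\kappa-1}$, and $\mathcal D[Y^+]$ into $B\mathcal C^\kappa$.*

*Proof.* An edge $(c,s)<(c',s')$ factors through $(c,s')$, so we may change the state and the cut separately. Changing $t$ or $\tau$ only adds collars, which we ignore.

*Changing the state.* Distinct data have disjoint boxes, so we consider one datum.

For $\frac12\to1$ with $J=\emptyset$, we attach the closed shell $D^{\kappa+1}\times S^{3-\kappa}$ along its whole boundary. This adds cells of dimensions $\kappa+1$ and 4.

For $\frac12\to1$ with $J\neq\emptyset$, nothing is added if $\kappa=0$. If $\kappa=1$, we attach two copies of $I^2\times S^2$, each along three sides of the square. This does not change the homotopy type.

For $\frac12\to0$, the shell slit along $\partial_yN$, together with $N\cup N''$, forms a copy of $S^\kappa\times D^{4-\kappa}$ in $W^\sharp$. Its part $J\times D^{4-\kappa}$ remains upper. So we attach $(S^\kappa\setminus J)\times D^{4-\kappa}$ along $(S^\kappa\setminus J)\times S^{3-\kappa}$. This adds cells of dimension at least 3.

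Thus every change of state gives a $\kappa$-connected cobordism.

*Changing the cut.* Let $M\colon P\to P'$ be the original cobordism. Let $Z$ be its intersection with the axes of value 1. Remove from $M$ the tubes $|y|<\tau$ around the axes of value $1$, and the tubes $|y|<4-\tau$ around the axes of value $\frac12$. Call the result $M^\circ$. Let $B^\circ\subset M^\circ$ be the union of $P\cap M^\circ$ and the walls of the tubes of value 1.

The new cobordism is obtained from its incoming boundary by attaching $M^\circ$ along $B^\circ$. The axes have codimension at least 3. So $(M^\circ,B^\circ)$ and $(M,P\cup Z)$ have the same sets of components and the same fundamental groups, compatibly with the inclusions.

The pair $(M,P\cup Z)$ is always $(\kappa-1)$-connected, and it is $\kappa$-connected if the state is effective. Hence the same holds for the new cobordism. ∎

*Proof of Theorem 7.1.* The zero state defines a section of the second map in (7.2). Its composite with $\Phi$ is the equivalence of Lemma 6.1. So $\Phi\colon\mathcal D[Y]\to B\mathcal C^{\kappa-1}$ is an equivalence.

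The zero state is effective on $\mathrm{Cut}^\kappa$, so we have maps
$$\mathcal D[\mathrm{Cut}^\kappa]\longrightarrow\mathcal D[Y^+]\xrightarrow{\ \Phi\ }B\mathcal C^\kappa\longrightarrow B\mathcal C^{\kappa-1}.$$
The composite of the first two is an equivalence by Lemma 6.1. The composite of the last two is an equivalence by (7.2) and the previous paragraph. By two-out-of-six, all three maps are equivalences. ∎

## 8. The stable homology

A $\theta$-manifold $W$ with boundary $P$ is a cobordism $\emptyset\to P$. So $B\mathrm{Homeo}^\theta_\partial(W)$ maps to the space of paths from $\emptyset$ to $P$ in $B\mathcal C\simeq\Omega^{\infty-1}MT\theta$. After translation to the base component, this is the map $\alpha_W$ of Theorem B.

For a bundle $E\to B$ with closed fibres, the family of paths is represented by the long manifold $E\times(0,1)\to B\times\mathbb R$, with opposite signs at its two ends. So up to sign $\alpha_W$ is the usual parametrised Pontryagin–Thom map. Gluing on a fixed cobordism changes the paths only by concatenation with a fixed path.

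### Proof of Theorem B

Let $\mathcal E_p$ be the stack of bundles of chains $S^3\to P_0\to\dots\to P_p$ of 1-connected $\theta$-cobordisms, with the initial $S^3$ trivialised. These stacks form a semi-simplicial object over $\mathcal C^1_\bullet$.

Its realisation is contractible. Indeed, prefixing $S^3\times I$ to the first cobordism is an equivalence in each degree. This self-map is also null-homotopic: regarding $S^3\times I$ as a new first cobordism gives a $(p+1)$-simplex whose initial vertex is constant.

By isotopy extension, the homotopy fibre of $|\mathcal E_p|\to|\mathcal C_p^1|$ is
$$\mathcal M(P_0)=\coprod_{V}B\mathrm{Homeo}^\theta_\partial(V),$$
where $V$ runs over the simply connected $\theta$-cobordisms $S^3\to P_0$. The face $d_0$ acts on these fibres by gluing on $P_0\to P_1$. The other faces act by the identity.

Let $\Xi\colon S^3\to S^3$ be the twice punctured $H$ in the spin case, and the twice punctured $H\#\mathbb{CP}^2$ in the oriented case. Take mapping telescopes under prefixing $\Xi$. The total realisation stays contractible, and the fibres become telescopes $\mathcal M_\infty(P_0)$.

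Each $\Xi\cup V$ is admissible, and $\Xi$ contains a summand $H$. So Theorem 5.1, applied to $(S^3\times I)\sqcup M$, shows that every 1-connected $M\colon P\to Q$ induces a homology isomorphism $\mathcal M_\infty(P)\to\mathcal M_\infty(Q)$.

The homology fibration theorem [MS], [ERW, §6] states that if all face maps induce homology isomorphisms on homotopy fibres, then these fibres have the homology of the homotopy fibre of the realisation. Hence
$$\mathcal M_\infty(P)\longrightarrow\Omega B\mathcal C^1\simeq\Omega B\mathcal C\simeq\Omega^\infty MT\theta$$
is a homology isomorphism. The two equivalences are Theorem 7.1 and Theorem C. On $\mathcal M(P)$, the map sends a cobordism to the path it defines.

Now let $W$ be admissible with $g(W)\ge2k+3$. Regard $W^\circ=W\setminus\operatorname{int}D^4$ as a cobordism $S^3\to\partial W$. Apply Theorem 5.1 to $\Xi$, glued at the boundary component $S^3$. It shows that $B\mathrm{Homeo}^\theta_\partial(W^\circ)$ has the same $H_k$ as its component of $\mathcal M_\infty(\partial W)$. So Theorem B holds for $W^\circ$.

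It remains to show that filling in the disc is an isomorphism on $H_k$. If $\partial W\ne\emptyset$, this is Theorem 5.1.

If $W$ is closed, resolve the stack of $\theta$-bundles with fibre $W$ by finite sets of fibrewise $\theta$-embeddings $\mathbb R^4\to W$ with distinct centres and distinct labels in $\mathbb Z$. For germs, any finite set of vertices has a common neighbour, so the complex is contractible. By (S1), $B\mathrm{Homeo}^\theta(W)$ is the homotopy colimit of the resulting spaces over the label sets $T$.

By shrinking the embeddings and using isotopy extension, the space with label set $T$ is $B\mathrm{Homeo}^\theta_\partial$ of $W$ minus $|T|$ open discs. The face maps fill in discs, and by Theorem 5.1 they are isomorphisms on $H_q$ for $q\le k$. Lemma 2.1 completes the proof. ∎

### Two consequences

**Corollary 8.1 (Mumford conjecture for topological 4-manifolds).** *Let $X$ be a closed simply connected 4-manifold. In degrees $k\le(g(X)-3)/2$, the graded vector space $H_*(B\mathrm{Homeo}^+(X);\mathbb Q)$ agrees with the free graded-commutative algebra on*
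$$\bigoplus_{i>0}H_{i+4}(B\mathrm{STop}(4);\mathbb Q),$$
*where the $i$-th summand is placed in degree $i$. Dually, for linearly independent homogeneous classes $c\in H^{>4}(B\mathrm{STop}(4);\mathbb Q)$, the Miller–Morita–Mumford classes $\kappa_c$ satisfy no relations in this range other than graded commutativity.*

*Proof.* Apply Theorem B, the Thom isomorphism, and the standard description of the rational homology of an infinite loop space. The spin and oriented classifying spaces differ by a fibre $B\mathbb Z/2$, which is rationally trivial. ∎

For example, the Pontryagin classes are algebraically independent in $H^*(B\mathrm{Top}(4);\mathbb Q)$ by [GRW4]. So the corollary applies to all monomials of degree greater than 4 in $p_1,p_2,p_3,\dots$. On smooth bundles, $\kappa_c$ vanishes for every monomial that involves some $p_i$ with $i\ge3$.

**Corollary 8.2 (stable smoothing of bundles up to bordism).** *Let $W$ be a closed smooth simply connected 4-manifold with an open disc removed. Let $E\to B$ be a topological $W$-bundle over a closed connected oriented manifold, trivialised near the boundary. Suppose that its vertical tangent microbundle has a vector bundle structure extending the given one near the boundary. Then for large $j$, the stabilised classifying map $B\to B\mathrm{Homeo}_\partial(W\#jH)$ is oriented bordant to the classifying map of a smooth bundle.*

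*Proof.* Choose $\theta$ so that $W$ is admissible. The vector bundle structure lifts the Pontryagin–Thom map of $E$ to the infinite loop space of the corresponding smooth Thom spectrum.

By [GRW3, Theorem 1.5], the map from $\operatorname{hocolim}_jB\mathrm{Diff}_\partial(W\#jH)$ to a component of that space is a homology isomorphism. It is therefore an isomorphism on oriented bordism. So some smooth bundle has the same image as $E$ in the oriented bordism of $\Omega_0^\infty MT\theta$.

By Theorem B, $\alpha_{W\#jH}$ is injective on oriented bordism in degree $\dim B$ once $j$ is large. ∎

## References

[ADH] A. Amabel, A. Debray, P. Haine, *Differential cohomology: categories, characteristic classes, and connections*, arXiv:2109.12250.

[BBP] D. Berwick-Evans, P. Boavida de Brito, D. Pavlov, *Classifying spaces of infinity-sheaves*, Algebr. Geom. Topol. 24 (2024).

[Ca] A. Casson, *Three lectures on new infinite constructions in 4-dimensional manifolds*, in À la recherche de la topologie perdue, Birkhäuser, 1986.

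[EGM] Y. Eliashberg, S. Galatius, N. Mishachev, *Madsen–Weiss for geometrically minded topologists*, Geom. Topol. 15 (2011).

[EK] R. Edwards, R. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971).

[ERW] J. Ebert, O. Randal-Williams, *Semisimplicial spaces*, Algebr. Geom. Topol. 19 (2019).

[Fr] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[FQ] M. Freedman, F. Quinn, *Topology of 4-manifolds*, Princeton, 1990.

[Ga] D. Gauld, *Mersions of topological manifolds*, Trans. Amer. Math. Soc. 149 (1970).

[GK] M. Gomez Lopez, A. Kupers, *The homotopy type of the topological cobordism category*, Doc. Math. 27 (2022).

[GMTW] S. Galatius, I. Madsen, U. Tillmann, M. Weiss, *The homotopy type of the cobordism category*, Acta Math. 202 (2009).

[GRW1] S. Galatius, O. Randal-Williams, *Stable moduli spaces of high-dimensional manifolds*, Acta Math. 212 (2014).

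[GRW2] S. Galatius, O. Randal-Williams, *Homological stability for moduli spaces of high dimensional manifolds. I*, J. Amer. Math. Soc. 31 (2018).

[GRW3] S. Galatius, O. Randal-Williams, *Homological stability for moduli spaces of high dimensional manifolds. II*, Ann. of Math. 186 (2017).

[GRW4] S. Galatius, O. Randal-Williams, *Algebraic independence of topological Pontryagin classes*, J. Reine Angew. Math. 802 (2023).

[Ha] J. Harer, *Stability of the homology of the mapping class groups of orientable surfaces*, Ann. of Math. 121 (1985).

[HV] A. Hatcher, K. Vogtmann, *Tethers and homology stability for surfaces*, Algebr. Geom. Topol. 17 (2017).

[Ka] S. Kaplan, *Constructing framed 4-manifolds with given almost framed boundaries*, Trans. Amer. Math. Soc. 254 (1979).

[KL] H. Konno, J. Lin, *Homological instability for moduli spaces of smooth 4-manifolds*, arXiv:2211.03043.

[Ko] H. Konno, *Diffeomorphism groups and gauge theory for families*, arXiv:2604.15087.

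[KS] R. Kirby, L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Princeton, 1977.

[Ku] A. Kupers, *Proving homological stability for homeomorphisms of manifolds*, arXiv:1510.02456.

[McD] D. McDuff, *The homology of some groups of diffeomorphisms*, Comment. Math. Helv. 55 (1980).

[MS] D. McDuff, G. Segal, *Homology fibrations and the "group-completion" theorem*, Invent. Math. 31 (1976).

[MW] I. Madsen, M. Weiss, *The stable moduli space of Riemann surfaces: Mumford's conjecture*, Ann. of Math. 165 (2007).

[PRT] M. Powell, A. Ray, P. Teichner, *The 4-dimensional disc embedding theorem and dual spheres*, arXiv:2006.05209.

[Si] L. Siebenmann, *Deformation of homeomorphisms on stratified sets*, Comment. Math. Helv. 47 (1972).

[Th] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974).
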